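\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{pro}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{fed}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}
\newtheorem{exa}[teo]{Example}

\def\N{\mathbb N}\def\R{\mathbb R}\def\C{\mathbb C}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cK{\mathcal K}
\def\cL{\mathcal L}\def\cX{\mathcal X}\def\cZ{\mathcal Z}
\def\ca{\mathbf a}\def\cb{\mathbf b}
\def\al{\alpha}\def\la{\lambda}\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gen}{span}

\begin{document}

\title{\bf Frames with prescribed norms and the Schur--Horn theorem in Hilbert space}
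\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the diagonals of an arbitrary bounded self-adjoint operator on a separable Hilbert space. This solves the frame design problem with prescribed norms, frame operator and excess in infinite dimension. Earlier characterizations hold up to the multiplicities of the extreme points of the essential spectrum. The remaining question, known as the kernel problem, was open even for positive compact operators with one-dimensional kernel. We show that its answer is a Dini condition on the defect in the majorization inequalities. The condition arises by regarding a sequence of excess $p$ as a completion, by $p$ vectors, of a sequence without excess.
\end{abstract}

\noindent AMS subject classification: 42C15, 47B15, 47B07, 15A42.

\noindent Keywords: frames, frame completions, majorization, Schur--Horn theorem, diagonals of operators, kernel problem.

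\tableofcontents

\section{Introduction}

A sequence $\cF=\{f_i\}_{i\in I}$ in a Hilbert space is a Bessel sequence when its frame operator $S_\cF=\sum_i f_i\otimes f_i$ is bounded, and it is a frame when $S_\cF$ is also invertible. The spectrum of $S_\cF$ governs the stability of reconstruction, while $\|f_i\|^2$ is the energy spent on the $i$-th measurement. The frame design problem asks which norms are compatible with a given frame operator. The squared norms are the diagonal entries of the Gram matrix, so in $\C^d$ the answer is the majorization relation given by the Schur--Horn theorem.

This answer underlies the theory of frame completions, in which an initial sequence is enlarged by vectors of prescribed norms \cite{FMiP}. Massey, Ruiz and Stojanoff \cite{MRS} combined it with Lidskii's inequality to reduce the search for optimal completions to a convex problem. Their conjecture that one spectrum is optimal for all convex potentials was confirmed in \cite{MRS2,FMaP}. In infinite dimension the first step of that program, the description of the attainable frame operators, has not been available in general. As shown in \cite{AMRS}, it amounts to describing the set $\cD(A)$ of all diagonals of a bounded self-adjoint operator $A$.

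Much is known about this set. Neumann \cite{Neu} found its $\ell^\infty$-closure. Kadison \cite{Kad} determined it for projections, and discovered an integrality obstruction that the closure does not detect. Positive compact operators were treated by Arveson and Kadison \cite{AK} and by Kaftal and Weiss \cite{KW}, and operators with finite spectrum by Bownik and Jasper \cite{BJ0}. M\"uller and Tomilov \cite{MT} gave a sufficient condition of Blaschke type. The most complete results are those of Bownik and Jasper \cite{BJ1,BJ2}. They characterize the sequences that are diagonals of \emph{some} operator that agrees with $A$ except for the multiplicities of the extreme points of the essential spectrum.

Those multiplicities are a serious obstacle. Let $A\geq0$ be compact, with positive eigenvalues $\la_1\geq\la_2\geq\dots$ and kernel of dimension $p$, and let $\al_1\geq\al_2\geq\dots>0$ be majorized by $(\la_j)$, with the same sum. If $p=0$, then $(\al_i)\in\cD(A)$ by \cite{KW}. Loreaux and Weiss \cite{LW} settled the case $p=\infty$. For $0<p<\infty$ they proved that the inequality
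$$
\sum_{i\leq n+p}\al_i\leq\sum_{j\leq n}\la_j\qquad\text{for all large } n
$$
is sufficient, and that it is necessary up to an error $o(\la_{n+1})$. The gap was narrowed in \cite{BJ1}, where the question is called the \emph{kernel problem}, and its non-compact versions are left open in \cite{BJ2}. To our knowledge it had not been solved for any finite $p\geq1$.

In this paper we solve the kernel problem, and we obtain the Schur--Horn theorem for every bounded self-adjoint operator. In the situation above, put $\delta(s)=\sum_j(\la_j-s)_+-\sum_i(\al_i-s)_+$. We prove in Theorem \ref{teo kernel} that
$$
(\al_i)\in\cD(A)\iff \int_0^1\ \sup_{0<s\leq r}\big(ps-\delta(s)\big)_+\ \frac{dr}{r^2}<\infty\ .
$$
For a general operator, Theorem \ref{teo main} shows that the diagonals are exactly the direct sums of pieces of two explicit types. The same integral appears there at the endpoints of the spectrum.

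The new condition comes from frame completions. A sequence whose Gram matrix has a $p$-dimensional kernel is obtained by adding $p$ vectors to a sequence with injective Gram matrix, in such a way that the two frame operators have a finite, nonzero relative determinant. This limits how far the small eigenvalues can move, and the integral above measures that limitation exactly. The other conditions in Theorem \ref{teo main} go back in substance to \cite{Kad,MT,BJ1,BJ2}. Since we need them for a fixed operator, we give independent proofs that do not use the theorems of \cite{BJ1,BJ2}.

The contents are arranged as follows. Section \ref{sec pre} fixes the notation, states the problem and lists the results that we use without proof. Section \ref{sec main} contains the statements of the two main theorems. We prove necessity in Section \ref{sec nec} and construct the bases in Section \ref{sec suf}. Section \ref{sec cons} gives the consequences for frames and for two classes of operators, together with an example. A lemma on finite sections of numerical sequences is deferred to the Appendix.

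\section{Preliminaries}\label{sec pre}

We first fix the notation and translate the design problem into a question about diagonals. We then recall what is needed from majorization and perturbation theory.

\subsection{General notations}

Hilbert spaces are complex and separable, and $A$ always denotes a bounded self-adjoint operator on a space $\cH$. We write $R(A)$ for its range, $E_A$ for its spectral measure, and $A_\cK$ for its compression to a closed subspace $\cK$. The zero operator in dimension $p\in\{0,1,\dots,\infty\}$ is $0_p$. We put $x\otimes y\,(z)=\langle z,y\rangle x$ and $t_+=\max\{t,0\}$. Throughout the paper,
$$
m=\min\sigma(A),\qquad M=\max\sigma(A),\qquad u=\min\sigma_e(A),\qquad v=\max\sigma_e(A),
$$
where $\sigma_e(A)$ is the essential spectrum. The last two numbers are defined when $\dim\cH=\infty$.

A \emph{family} $\ca=(\al_i)_{i\in I}$ is a bounded, finite or countable list of real numbers, whose order is irrelevant. We write $\ca_F=(\al_i)_{i\in F}$, and $(\ca,\cb)$ for a concatenation. A point is an \emph{accumulation point} of $\ca$ if each of its neighborhoods contains $\al_i$ for infinitely many $i$. We use the counting measures $\nu_A=\tr E_A(\cdot)$ and $\nu_\ca=\#\{i:\al_i\in\cdot\}$.

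We write $\ca\in\cD(A)$ if there is an orthonormal basis (ONB) $\{e_i\}_{i\in I}$ of $\cH$ with $\langle Ae_i,e_i\rangle=\al_i$. If $\cH=\bigoplus_k\cK_k$, the concatenation of diagonals of the compressions $A_{\cK_k}$ is a diagonal of $A$. The \emph{direct sum} of pairs $(A_k,\ca_k)$ consists of $\bigoplus_kA_k$ and the concatenation of the families $\ca_k$.

For a function $\delta$ we denote its one-sided \emph{lower} limits by
$$
\delta(c\pm)=\liminf_{s\downarrow0}\delta(c\pm s)\ .
$$

\subsection{Frames with prescribed parameters}

Let $\cG=\{g_i\}_{i\in I}$ be a Bessel sequence, with analysis operator $T_\cG x=(\langle x,g_i\rangle)_{i\in I}$, so that $S_\cG=T_\cG^*T_\cG$. We call $\dim\ker T_\cG^*$ the \emph{excess} of $\cG$. The following correspondence is well known (see \cite{AMRS}).

\begin{pro}\label{pro frames}
Let $B\geq0$, and let $B'$ be its restriction to $\overline{R(B)}$. There is a Bessel sequence $\cG$ of excess $p$ with $S_\cG=B$ and $\|g_i\|^2=\al_i$ if and only if $\ca\in\cD(B'\oplus0_p)$.
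\end{pro}
\begin{proof}
The Gram matrix $T_\cG T_\cG^*$ has diagonal $(\|g_i\|^2)$. By the polar decomposition it is unitarily equivalent to $B'\oplus0_p$. Conversely, if $A=B'\oplus0_p$ has diagonal $\ca$ in the ONB $\{e_i\}$, take $g_i=A^{1/2}e_i$.
\end{proof}

The frame operator of a completion $(\cF_0,\cG)$ is $S_{\cF_0}+S_\cG$. Hence arbitrary positive operators $B$ occur, even if one is only interested in completions that are frames. Adding a scalar to $A$ only translates its diagonals, so we are led to the following question.

\medskip\noindent{\bf Problem:} Given a bounded self-adjoint operator $A$, describe $\cD(A)$ in terms of the spectral data of $A$.

\subsection{Majorization and gap functions}

If $\dim\cH=\infty$, we associate with a pair $(A,\ca)$ the function
\begin{equation}\label{eq delta}
\delta(s)=\begin{cases}\tr(A-s)_+-\sum_i(\al_i-s)_+& \text{for } s>v,\\[2pt]
\tr(s-A)_+-\sum_i(s-\al_i)_+& \text{for } s<u.\end{cases}
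\end{equation}
The traces are finite. Thus $\delta\geq0$ forces the accumulation points of $\ca$ to lie in $[u,v]$. This way of expressing majorization is used systematically in \cite{BJ0,BJ1,BJ2}.

Suppose that $A$ is compact. List its positive eigenvalues $\la_j$ and the positive entries $\al_i$ in decreasing order, completing with zeros. For $q\geq0$ and $\la_n>0$ we have
\begin{equation}\label{eq partial}
\sum_{i\leq n+q}\al_i\leq(n+q)\la_n+\sum_i(\al_i-\la_n)_+=\sum_{j\leq n}\la_j+q\la_n-\delta(\la_n)\ .
\end{equation}

\begin{fed}\label{def gap}
Assume that $\sigma_e(A)$ has at most two points and coincides with the set of accumulation points of $\ca$. A \emph{gap function} for $(A,\ca)$ is a continuous, locally piecewise linear function $\delta$ on $\R\setminus\sigma_e(A)$ that has integer slopes, vanishes for large $|s|$, and satisfies $\delta''=\nu_A-\nu_\ca$. The last condition says that the slope jumps at $s$ by $\dim\ker(A-s)-\#\{i:\al_i=s\}$.
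\end{fed}

Outside $[u,v]$ a gap function is necessarily given by Eq.~\eqref{eq delta}. On $(u,v)$ it is determined up to an affine function with integer slope. In finite dimension, a nonnegative gap function exists exactly when $\ca$ has $\dim\cH$ entries and is majorized by the eigenvalues of $A$. By the classical Schur--Horn theorem, this is equivalent to $\ca\in\cD(A)$ (see \cite{Bha,Horn}).

We shall use three infinite-dimensional results. The first is needed only for $p=0$ and $p=\infty$.

\begin{teo}[Kaftal--Weiss \cite{KW}, Loreaux--Weiss \cite{LW}]\label{teo KW}
Let $A\geq0$ be compact, with $\dim\cH=\infty$ and $p=\dim\ker A$, and let $\al_1\geq\al_2\geq\dots>0$. Assume that $\sum_i\al_i=\tr A\leq\infty$ and that $\sum_{i\leq n}\al_i\leq\sum_{j\leq n}\la_j$ for all $n$. Assume also that, for each integer $1\leq q\leq p$, we have $\sum_{i\leq n+q}\al_i\leq\sum_{j\leq n}\la_j$ for all large $n$. Then $\ca\in\cD(A)$.
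\end{teo}

\begin{teo}[Kadison \cite{Kad}]\label{teo Kad}
Let $(\pi_i)_{i\in I}$ be a diagonal of an orthogonal projection, and let $I=I_0\sqcup I_1$. If $\sum_{I_0}\pi_i$ and $\sum_{I_1}(1-\pi_i)$ are finite, then their difference is an integer.
\end{teo}

Kadison uses the partition at $1/2$. Any other partition with finite sums differs from it in finitely many indices, and each of them changes the difference by $\pm1$.

\begin{teo}[M\"uller--Tomilov \cite{MT}]\label{teo MT}
If $u<\al_i<v$ for all $i$ and $\sum_i(\al_i-u)(v-\al_i)=\infty$, then $\ca\in\cD(A)$.
\end{teo}

\subsection{Finite rank perturbations}

The next statement collects Krein's trace formula \cite[Ch.~8]{Yaf} and the Weinstein--Aronszajn formula \cite[IV.6]{Kato}.

\begin{teo}\label{teo Krein}
Let $A,B$ be bounded and self-adjoint, with $A-B$ of finite rank, and put $W(z)=\det\big((B-z)(A-z)^{-1}\big)$.
\begin{enumerate}
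\item There is a real integrable function $\xi$, supported in the convex hull of $\sigma(A)\cup\sigma(B)$, with the following properties. For every smooth $f$ the operator $f(A)-f(B)$ is trace class, and
$$
\tr\big(f(A)-f(B)\big)=\int f'\,\xi\ .
$$
For $z$ outside that interval, $W(z)=\exp\big(-\int\xi(t)(t-z)^{-1}dt\big)$. If $A\geq B$, then $\xi\geq0$.
\item If $A$ is compact, then $W$ is meromorphic on $\C\setminus\{0\}$, and its order at $t\neq0$ is $\dim\ker(B-t)-\dim\ker(A-t)$.
\end{enumerate}
\end{teo}

\section{The diagonals of a self-adjoint operator}\label{sec main}

We now state the main results. Their proofs occupy the next two sections.

\begin{fed}\label{def Dini}
Let $\delta\geq0$ be a function on an interval $(0,r_0]$, and let $p\in\{0,1,\dots,\infty\}$. Put $\omega_q(r)=\sup_{0<s\leq r}\,(qs-\delta(s))_+$. We say that $\delta$ satisfies $(D_p)$ if
$$
\int_0^{r_0}\frac{\omega_q(r)}{r^2}\,dr<\infty\qquad\text{for every integer } 0\leq q\leq p\ .
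$$
\end{fed}

The condition depends only on the values of $\delta$ near $0$, and for finite $p$ it is enough to take $q=p$. Since $\omega_q$ is nondecreasing, convergence of the integral implies $\omega_q(r)=o(r)$. In particular, $(D_\infty)$ means that $\delta(s)/s\to\infty$.

\begin{teo}[The kernel problem]\label{teo kernel}
Let $A\geq0$ be compact, with $\dim\cH=\infty$ and $p=\dim\ker A$. Let $\ca$ be an infinite family of strictly positive numbers, and let $\delta$ be given by Eq.~\eqref{eq delta}. Then $\ca\in\cD(A)$ if and only if
$$
\delta\geq0\ \text{ on }(0,\infty),\qquad \sum_i\al_i=\tr A,\qquad\text{and}\qquad \delta\text{ satisfies }(D_p).
$$
\end{teo}

Zero entries of a diagonal of a positive operator correspond to basis vectors in the kernel, so excluding them is no restriction. For general operators we need two kinds of building blocks.

\begin{fed}\label{def basic}
A pair $(A,\ca)$ is \emph{basic of type I} if it has a gap function $\delta\geq0$ such that the following two conditions hold at each $c\in\sigma_e(A)$.
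\begin{enumerate}
\item[(a)] For each sign, if $\sum_{0<\pm(\al_i-c)<r}|\al_i-c|<\infty$ for small $r$, then $\delta(c\pm)\leq\delta(c\mp)$.
\item[(b)] One of the following holds:
\begin{enumerate}
\item[(b1)] $\delta(c+)>0$ and $\delta(c-)>0$;
\item[(b2)] $c=m$ (resp.\ $c=M$), no entry equals $c$, and $s\mapsto\delta(c+s)$ (resp.\ $s\mapsto\delta(c-s)$) satisfies $(D_p)$ with $p=\dim\ker(A-c)$.
\end{enumerate}
\end{enumerate}
The pair is \emph{basic of type II} if $\dim\cH=\infty$, $u<v$, and the following two conditions hold, with $\delta$ as in Eq.~\eqref{eq delta}.
\begin{enumerate}
\item[(c)] If some entry is $\geq v$, then $\delta\geq0$ on $(v,\infty)$ and $\delta(v+)>0$. If some entry is $\leq u$, then $\delta\geq0$ on $(-\infty,u)$ and $\delta(u-)>0$.
\item[(d)] One of the following holds:
\begin{enumerate}
\item[(d1)] $\sum_{u<\al_i<v}(\al_i-u)(v-\al_i)=\infty$;
\item[(d2)] $v$ is an accumulation point of $\ca$ and $\delta(v+)=\infty$;
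\item[(d3)] $u$ is an accumulation point of $\ca$ and $\delta(u-)=\infty$.
\end{enumerate}
\end{enumerate}
\end{fed}

\begin{teo}[Schur--Horn theorem]\label{teo main}
Let $A$ be a bounded self-adjoint operator on a separable Hilbert space. Then $\ca\in\cD(A)$ if and only if $(A,\ca)$ is a direct sum of at most countably many basic pairs.

In this case the decomposition can be chosen as follows. There are disjoint open intervals $(m_k,M_k)$ such that the $k$-th summand consists of the entries of $\ca$ in $(m_k,M_k)$ and of the restriction of $A$ to
$$
R\big(E_A(m_k,M_k)\big)\oplus N_k\oplus N_k'\ ,\qquad N_k\subseteq\ker(A-m_k),\quad N_k'\subseteq\ker(A-M_k).
$$
All the other summands are one-dimensional.
\end{teo}

\begin{rem}
In finite dimension, type I is ordinary majorization. For projections, the integrality of the slopes is Kadison's condition. The decomposition in Theorem \ref{teo main} involves only numerical data, namely the intervals and the dimensions of $N_k$ and $N_k'$. Proposition \ref{pro nec basic} will show that, apart from entries equal to $m$ or $M$, a diagonal can fail to be basic only by splitting at $u$ or at $v$. The pieces have their own essential spectra and may split again, which is why countably many summands are allowed.
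\end{rem}

\section{The gap function of an orthonormal basis}\label{sec nec}

In this section we fix an ONB $\cB=\{e_i\}_{i\in I}$ in which $A$ has diagonal $\ca$. The probability measure $\mu_i=\langle E_A(\cdot)e_i,e_i\rangle$ has mean $\al_i$. Hence
\begin{align*}
\phi_i(s)&:=\int(t-s)_+\,d\mu_i-(\al_i-s)_+=\int(s-t)_+\,d\mu_i-(s-\al_i)_+\\
&\phantom{:}=\min\Big\{\int(t-s)_+\,d\mu_i\ ,\ \int(s-t)_+\,d\mu_i\Big\}\ .
\end{align*}
These functions are continuous and nonnegative, so $\delta_\cB=\sum_i\phi_i:\R\to[0,\infty]$ is lower semicontinuous. It vanishes outside $(m,M)$.

\subsection{Elementary properties}

For $s\in[0,1]$ let $G(s,t)=\min\{s,t\}-st$ if $t\in[0,1]$, and $G(s,t)=0$ otherwise.

\begin{lem}\label{lem deltaB}
The following hold, where $\dim\cH=\infty$ in items 2--4.
\begin{enumerate}
\item If $\delta_\cB(s)=0$, then the closed spans of the $e_i$ with $\al_i<s$, with $\al_i=s$ and with $\al_i>s$ reduce $A$. On these subspaces $A\leq s$, $A=s$ and $A\geq s$, respectively.
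\item Outside $[u,v]$, the function $\delta_\cB$ equals the function $\delta$ of Eq.~\eqref{eq delta}.
\item $\delta_\cB(v)\leq\delta(v+)$, with equality if $\sum_i(\al_i-v)_+<\infty$. The symmetric statement holds at $u$.
\item Assume that $u<v$, that {\rm(d1)} fails, and that $\delta_\cB(u)$ and $\delta_\cB(v)$ are finite. Then $\sigma_e(A)=\{u,v\}$, and $\delta_\cB$ is finite and continuous on $[u,v]$. On $(u,v)$ it is locally piecewise linear, has integer slopes, and satisfies $\delta_\cB''=\nu_A-\nu_\ca$.
\end{enumerate}
\end{lem}
\begin{proof}
1. The equality $\phi_i(s)=0$ means that $\mu_i$ is carried by $(-\infty,s]$ or by $[s,\infty)$. The position of $\al_i$ tells which, and $\mu_i$ is a point mass if $\al_i=s$. If $\al_j\leq s<\al_i$, then $\langle Ae_i,e_j\rangle=\langle(A-s)e_i,e_j\rangle=\langle e_i,(A-s)_+e_j\rangle=0$.

2. Sum the first formula for $\phi_i$ if $s>v$, and the second one if $s<u$.

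3. The inequality is lower semicontinuity. If $\sum_i(\al_i-v)_+<\infty$, then both sides equal $\tr(A-v)_+-\sum_i(\al_i-v)_+$, by monotone convergence.

4. We may assume that $u=0$ and $v=1$. The function $\phi_i+\int G(\cdot,t)\,d\mu_i(t)-G(\cdot,\al_i)$ has zero second derivative on $(0,1)$, so it is affine on $[0,1]$. Summing over $i$ gives
\begin{equation}\label{eq Green}
\delta_\cB(s)+\tr G(s,A)=(1-s)\,\delta_\cB(0)+s\,\delta_\cB(1)+\sum_iG(s,\al_i)\ ,\qquad s\in[0,1].
\end{equation}
The right side is finite, because $G(s,t)\leq t(1-t)$ for $t\in[0,1]$. Taking $s=1/2$ we get $\int_{(0,1)}t(1-t)\,d\nu_A<\infty$. All the claims except the integrality now follow from Eq.~\eqref{eq Green} and dominated convergence.

Let $[s-\rho,s+\rho]\subset(0,1)$ contain no entry and no point of $\sigma(A)$. Put $\pi_i=\mu_i(s,\infty)$. On this interval $\phi_i$ is affine, with slope $-\pi_i$ if $\al_i<s$ and $1-\pi_i$ if $\al_i>s$. Since $\phi_i\geq0$, we have $\rho\,|\phi_i'(s)|\leq\phi_i(s)$. Therefore
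$$
\delta_\cB'(s)=\sum_{\al_i>s}(1-\pi_i)-\sum_{\al_i<s}\pi_i\ ,
$$
and both sums are finite. Theorem \ref{teo Kad}, applied to $E_A(s,\infty)$, shows that this is an integer.
\end{proof}

\subsection{The obstruction produced by a kernel}

\begin{pro}\label{pro Dini}
Let $A\geq0$ and $p=\dim\ker A$. Assume that all $\al_i>0$, and that $\delta_\cB$ is finite and continuous on some interval $(0,r_0]$. Then $\delta_\cB$ satisfies $(D_p)$.
\end{pro}
\begin{proof}
Fix an integer $1\leq q\leq p$, and let $\Pi$ be the projection onto $\ker A$. The vectors $\Pi e_i$ are total in $\ker A$, so there is a set $F$ of $q$ indices for which they are linearly independent. Let $P$ be the projection onto $\cK=\gen\{e_i:i\in F\}$, let $Q=I-P$, and put
$$
B=A^{1/2}QA^{1/2}\leq A\ .
$$
Thus $B$ is the frame operator of $\{A^{1/2}e_i\}_{i\notin F}$, and $A$ is that of its completion by $q$ vectors. Let $\xi\geq0$ and $W$ be given by Theorem \ref{teo Krein} for the pair $A,B$. For $\eps>0$ we have $I-A(A+\eps)^{-1}\geq\Pi$, and hence
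$$
\exp\Big(-\int\frac{\xi(t)}{t+\eps}\,dt\Big)=W(-\eps)=\det\big(I-A(A+\eps)^{-1}\big)_\cK\geq\det\Pi_\cK>0\ .
$$
Put $\Xi(s)=\int_0^s\xi$. Letting $\eps\to0$ and using Tonelli's theorem, we obtain
\begin{equation}\label{eq Xi}
\int_0^\infty\frac{\Xi(s)}{s^2}\,ds=\int_0^\infty\frac{\xi(t)}{t}\,dt<\infty\ .
\end{equation}

The pair $A,\,QAQ$ has the same function $\xi$. Indeed, for $k\geq1$,
$$
\tr\big(A^k-B^k\big)=\tr\big(A^k-(AQ)^k\big)=\tr\big(A^k-(QAQ)^k\big)\ .
$$
For the first equality, expand $Q=I-P$ and use the cyclicity of the trace in each term, which has finite rank. The second holds because $(QAQ)^k=Q(AQ)^k$ and $\tr P(AQ)^k=0$. So the two compactly supported functions have the same moments, and they coincide.

Let $r_1=\min\{r_0,\min_{i\in F}\al_i\}$. Take a smooth $\varphi\geq0$ supported in $(0,r_1)$, and put $f(t)=\int\varphi(s)(s-t)_+\,ds$. Then $f$ is smooth and convex, and $f(\al_i)=0$ for $i\in F$. We have
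\begin{align*}
\int\varphi\,\delta_\cB&=\sum_i\big(\langle f(A)e_i,e_i\rangle-f(\al_i)\big)\\
&=\tr\big(f(A)-f(QAQ)\big)+q\,f(0)+\sum_{i\notin F}\big(\langle f(QAQ)e_i,e_i\rangle-f(\al_i)\big)\\
&\geq\int f'\,\xi+q\,f(0)=\int\varphi(s)\,\big(qs-\Xi(s)\big)\,ds\ ,
\end{align*}
where the sum over $i\notin F$ was discarded by Jensen's inequality. By continuity, $qs-\delta_\cB(s)\leq\Xi(s)$ on $(0,r_1)$. Since $\Xi$ is nonnegative and nondecreasing, $\omega_q\leq\Xi$ there, and Eq.~\eqref{eq Xi} finishes the proof.
\end{proof}

The diagonal of a positive operator sums to its trace. So Lemma \ref{lem deltaB}(2) and Proposition \ref{pro Dini} prove the necessity in Theorem \ref{teo kernel}.

\subsection{Partitions into basic pairs}

\begin{pro}\label{pro nec basic}
Let $\dim\cH=\infty$. Assume that $m<\al_i<M$ for all $i$, and that $\delta_\cB(c)>0$ for each $c\in\{u,v\}\cap(m,M)$. Then $(A,\ca)$ is basic of type II, or it is basic of type I with gap function $\delta_\cB$.
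\end{pro}
\begin{proof}
Suppose first that $u=v=c$. By Lemma \ref{lem deltaB}(2), the entries tend to $c$ and $\delta_\cB$ is a gap function. By Lemma \ref{lem deltaB}(3), $\delta_\cB(c)\leq\delta(c\pm)$, with equality on each side where the sum in (a) is finite. This gives (a), and it gives (b1) if $m<c<M$. If $c\in\{m,M\}$, then (b2) follows from Proposition \ref{pro Dini}, applied to $A-m$ or to $M-A$.

Now let $u<v$. If some entry is $\geq v$, then $v<M$, so $\delta(v+)\geq\delta_\cB(v)>0$. The same applies at $u$, so (c) holds. If (d) holds, the pair is of type II. Assume that (d) fails. Then $\ca$ can accumulate only at $u$ and $v$.

If $v$ were not an accumulation point, then $u$ would be one, and $\sum_i(\al_i-u)_+$ would be finite. This would give
$$
\delta(u-)\geq\delta_\cB(u)=\tr(A-u)_+-\sum_i(\al_i-u)_+=\infty\ ,
$$
which is (d3). So $v$ is an accumulation point, and by symmetry so is $u$. Since (d2) and (d3) fail, $\delta_\cB(u)$ and $\delta_\cB(v)$ are finite. By Lemma \ref{lem deltaB}(4), $\delta_\cB$ is a gap function, and its limits at $u$ and $v$ from inside $(u,v)$ are $\delta_\cB(u)$ and $\delta_\cB(v)$. Conditions (a) and (b) follow as in the first paragraph.
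\end{proof}

The decomposition below is the decoupling of \cite{BJ1,BJ2}, performed at all points at once. It is analogous to the decomposition of a martingale transport into irreducible components \cite{BeJu}.

\begin{proof}[Proof of Theorem \ref{teo main}: necessity]
Let $(m_k,M_k)$ be the components of the bounded open set $\{\delta_\cB>0\}$. Let $\cH_k$ be the closed span of the $e_i$ with $\al_i\in(m_k,M_k)$. Apply Lemma \ref{lem deltaB}(1) at $m_k$ and at $M_k$. It shows that $\cH_k$ reduces $A$, that $m_k\leq A\leq M_k$ on $\cH_k$, and that for $e_i\notin\cH_k$ the measure $\mu_i$ is carried by $(-\infty,m_k]$ or by $[M_k,\infty)$.

Hence $\cH_k$ has the form stated in the theorem, and only the $e_i\in\cH_k$ contribute to $\delta_\cB$ on $(m_k,M_k)$. In particular, $m_k$ and $M_k$ are the endpoints of the spectrum of $A_{\cH_k}$. The corresponding pair is basic, by Proposition \ref{pro nec basic} or by the finite-dimensional theorem. Each remaining basis vector satisfies $\delta_\cB(\al_i)=0$, so it is an eigenvector.
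\end{proof}

\section{Construction of bases with prescribed diagonal}\label{sec suf}

It remains to show that $\ca\in\cD(A)$ for every basic pair, and we may assume that $\dim\cH=\infty$. We treat type I with one essential point in Sections \ref{sec one} and \ref{sec two}, type I with two essential points in Section \ref{sec cut}, and type II in Section \ref{sec II}.

\subsection{Positive compact operators}\label{sec one}

We remove the kernel one dimension at a time. Each step uses an interlacing sequence, as in the eigenstep construction of finite frames \cite{CFMPS}. The next lemma gives the condition under which such a step lowers the dimension of the kernel.

\begin{lem}\label{lem interlace}
Let $A\geq0$ be compact, with positive eigenvalues $\la_1\geq\la_2\geq\dots>0$ and with $1\leq p=\dim\ker A<\infty$. Let $\la_{j+1}\leq\beta_j\leq\la_j$, and assume that $\prod_j\beta_j/\la_j>0$. Then there is a unit vector $e$ with $\langle Ae,e\rangle=\sum_j(\la_j-\beta_j)$ such that $A_{e^\perp}$ has positive eigenvalues $(\beta_j)$ and kernel of dimension $p-1$.
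\end{lem}
\begin{proof}
Since $\sum_j(\la_j-\beta_j)\leq\la_1$, the product
$$
\Phi(z)=\frac1z\prod_j\frac{z-\beta_j}{z-\la_j}
$$
converges locally uniformly off $\sigma(A)$. By interlacing, each partial product has simple poles with positive residues of sum $1$. So it equals $\int(z-t)^{-1}d\mu^{(n)}(t)$ for a probability measure $\mu^{(n)}$ on $\sigma(A)$. A weak limit point $\mu$ satisfies $\Phi(z)=\int(z-t)^{-1}d\mu(t)$. The expansion at infinity shows that $\mu$ has mean $\sum_j(\la_j-\beta_j)$. Moreover,
$$
\mu(\{0\})=\lim_{\eps\downarrow0}\,(-\eps)\,\Phi(-\eps)=\lim_{\eps\downarrow0}\prod_j\frac{\beta_j+\eps}{\la_j+\eps}\geq\prod_j\frac{\beta_j}{\la_j}>0\ .
$$

Every point of $\sigma(A)$ is an eigenvalue, so there is a unit vector $e$ with spectral measure $\mu$. Put $Q=I-e\otimes e$ and $B=A^{1/2}QA^{1/2}$. For the pair $A,B$ we have $W(z)=1-\int t\,(t-z)^{-1}d\mu=z\,\Phi(z)$. By Theorem \ref{teo Krein}(2), the positive eigenvalues of $B$ are the $\beta_j$. They are also those of $QAQ$. Finally, $\ker A_{e^\perp}=\ker A\cap e^\perp$ because $A\geq0$, and this space has dimension $p-1$ because $\mu(\{0\})>0$.
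\end{proof}

\begin{proof}[Proof of Theorem \ref{teo kernel}: sufficiency]
For $p=0$ and $p=\infty$, Eq.~\eqref{eq partial} shows that Theorem \ref{teo KW} applies. (If $A$ has finite rank, use $\sum_i\al_i=\tr A$ for $n$ beyond the rank.) We argue by induction for $1\leq p<\infty$, in which case $A$ has infinite rank.

Put $\omega=\omega_1$, and choose $r_0$ such that $\omega(t)\leq t/2$ for $t\leq r_0$. Choose an entry $\al=\al_{i_0}<r_0$. Note that $\al\leq\la_1$ and $\delta=0$ on $[\la_1,\infty)$, since $\delta\geq0$. For $s>0$ define
\begin{align*}
g(s)&=\min\{s,\al\}-\delta(s)=\al+\sum_{i\neq i_0}(\al_i-s)_+-\sum_j(\la_j-s)_+\ ,\\
\Psi(s)&=\sup_{t>0}\,\big(g(t)-(t-s)_+\big)_+\ .
\end{align*}
The function $\Psi$ is nondecreasing and $1$-Lipschitz, and $g(s)\leq\Psi(s)\leq\min\{s,\al\}$. In particular $\Psi(\la_1)=\al$. We claim that
\begin{equation}\label{eq Psi}
\Psi(s)\leq\omega(2s)\qquad\text{for }0<s<r_0-\al\ .
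\end{equation}
Indeed, if $t\leq2s$, then $g(t)\leq\omega(2s)$. If $2s<t\leq r_0$, then $g(t)\leq t/2\leq t-s$. If $t>r_0$, then $g(t)\leq\al\leq t-s$.

Now put
$$
\beta_j=\la_j-\big(\Psi(\la_j)-\Psi(\la_{j+1})\big)\in[\la_{j+1},\la_j]\ ,
$$
so that $\sum_j(\la_j-\beta_j)=\al$. Let $\Xi(s)$ be the Lebesgue measure of $[0,s]\cap\bigcup_j[\beta_j,\la_j]$. Then $\Xi=\al=g$ on $[\la_1,\infty)$, and
$$
\Xi(s)=\max\big\{\Psi(\la_{j+1})\ ,\ \Psi(\la_j)-(\la_j-s)\big\}\leq\Psi(s)\qquad\text{for }s\in[\la_{j+1},\la_j]\ .
$$
By Eq.~\eqref{eq Psi} and $(D_1)$,
$$
\sum_j\log\frac{\la_j}{\beta_j}=\int_0^\infty\frac{\Xi(s)}{s^2}\,ds<\infty\ .
$$

We also have $g\leq\Xi$. To see this, let $s\in(\la_{j+1},\la_j]$, and note that $g$ is convex with integer slopes on $[\la_{j+1},\la_j]$. If its left slope at $s$ is $\leq0$, then $g(s)\leq g(\la_{j+1})\leq\Psi(\la_{j+1})$. Otherwise that slope is $\geq1$, and $g(s)\leq g(\la_j)-(\la_j-s)\leq\Psi(\la_j)-(\la_j-s)$.

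Lemma \ref{lem interlace} gives a unit vector $e$ with $\langle Ae,e\rangle=\al$. The function associated with $A_{e^\perp}$ and the remaining entries is
$$
\sum_j(\beta_j-s)_+-\sum_{i\neq i_0}(\al_i-s)_+=\Xi(s)-g(s)\geq\max\{0,\ \delta(s)-s\}\ .
$$
So it is nonnegative and satisfies $(D_{p-1})$. The remaining entries sum to $\tr A_{e^\perp}$, and $\dim\ker A_{e^\perp}=p-1$. By induction they form a diagonal of $A_{e^\perp}$.
\end{proof}

This settles the pairs of type I with $\sigma_e(A)=\{c\}$ that satisfy (b2). Indeed, we may assume that $c=m=0$. Then $\delta(0-)=0$, so (a) and $\delta\geq0$ give $\sum_i\al_i=\tr A$.

\subsection{Indefinite compact operators}\label{sec two}

We use an exhaustion argument of a kind that is standard in the study of diagonals (see \cite{Fan,MT}).

\begin{lem}\label{lem exhaust}
Let $\cA$ be a class of pairs with infinite families. Suppose that for every $(A,\ca)\in\cA$, $i_0\in I$, $x\in\cH$ and $\eta>0$ there are a finite set $F\ni i_0$ and a finite-dimensional subspace $\cK$ such that
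$$
\ca_F\in\cD(A_\cK),\qquad\dist(x,\cK)<\eta,\qquad(A_{\cK^\perp},\ca_{I\setminus F})\in\cA\ .
$$
Then $\ca\in\cD(A)$ for every pair in $\cA$.
\end{lem}
\begin{proof}
Enumerate $I$, and let $(x_n)$ be a dense sequence in which each term is repeated infinitely often. At step $n$ apply the hypothesis to the current pair, with the first unused index, the projection of $x_n$ onto the current space, and $\eta=1/n$. The sets $F$ so obtained partition $I$. The subspaces $\cK$ are mutually orthogonal and have dense span.
\end{proof}

\begin{pro}\label{pro indefinite}
Let $(A,\ca)$ be basic of type I, with $\sigma_e(A)=\{c\}$, and assume that {\rm(b1)} holds. Then $\ca\in\cD(A)$.
\end{pro}
\begin{proof}
Take $c=0$. We check the hypothesis of Lemma \ref{lem exhaust} for the class of all such pairs. The plan is to cut off a large finite block, leaving behind a small part of one positive eigenvalue and of one negative eigenvalue. Fix $i_0$, $x$, $\eta$, and an ONB of eigenvectors $\{h_j\}$, with real eigenvalues $\la_j$.

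\emph{Choice of constants.} Let $s_\pm>0$ be the smallest positive zero of $s\mapsto\delta(\pm s)$. The slope of $\delta$ increases at $\pm s_\pm$, so $\pm s_\pm=\la_{j_\pm}$ for some indices $j_\pm$. Put $\tau_0=\min\{\delta(0+),\delta(0-)\}>0$. Since the slopes are integers, there is $\kappa>0$, smaller than $\tau_0$ and than $s_\pm/2$, such that
$$
\delta(\pm s)\geq\min\{\kappa,(s_\pm-s)_+\}\qquad\text{for all }s>0\ .
$$
Choose $0<\rho<\kappa/2$ with $(\rho/\kappa)^{1/2}\|x\|<\eta/2$, and put $\eps=\rho/10$.

\emph{A finite section.} Let $J_0\ni j_\pm$ and $F_0\ni i_0$ be finite sets that contain all indices with $|\la_j|\geq\eps$ and $|\al_i|\geq\eps$, respectively. Take $J_0$ so large that $x$ is within $\eta/2$ of $\gen\{h_j:j\in J_0\}$. For finite sets $J,F$, let $\gamma$ be the function on $\R\setminus\{0\}$ defined as in Eq.~\eqref{eq delta}, using only $(\la_j)_{j\in J}$ and $\ca_F$.

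We apply Lemma \ref{lem section} of the Appendix on both sides of $0$ with a common target $\tau$. If $\tau_0=\infty$, any large $\tau$ will do. If $\tau_0<\infty$, we take $\tau=\tau_0$. This is allowed because, by (a), the entries are not summable on a side where $\delta(0\pm)>\tau_0$. We obtain $J\supseteq J_0$ and $F\supseteq F_0$ with $\min\{\delta,\kappa\}\leq\gamma\leq\delta+\eps$ and $|\gamma(0\pm)-\tau|<\eps$.

Both lists are infinite and tend to $0$. So we can enlarge $J$ or $F$, by terms whose absolute values add up to less than $\eps$, until $|J|=|F|$. This changes $\gamma$ only on $(-\eps,\eps)$, and by less than $\eps$. Now
\begin{equation}\label{eq gamma}
\gamma(\pm s)\geq\min\{\kappa-\eps,(s_\pm-s)_+\}\quad(s>0),\qquad\gamma\leq\delta+2\eps\ ,
\end{equation}
and $\theta=\sum_J\la_j-\sum_F\al_i$ satisfies $|\theta|<3\eps$.

\emph{Two rotations.} Put $\rho_-=\rho$ and $\rho_+=\rho+\theta$, and pick distinct indices $k_\pm\notin J$. In the plane spanned by $h_{j_\pm}$ and $h_{k_\pm}$ choose an ONB $y_\pm,z_\pm$ with
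$$
\langle Ay_\pm,y_\pm\rangle=\pm(s_\pm-\rho_\pm),\qquad\langle Az_\pm,z_\pm\rangle=\la_{k_\pm}\pm\rho_\pm\ .
$$
Then $|\langle z_\pm,h_{j_\pm}\rangle|^2=\rho_\pm/(s_\pm\mp\la_{k_\pm})\leq\rho/\kappa$. Let $\cK$ be spanned by $y_+$, $y_-$ and the $h_j$ with $j\in J\setminus\{j_+,j_-\}$. It follows that $\dist(x,\cK)<\eta$. Both $A_\cK$ and $A_{\cK^\perp}$ are diagonal in the rotated basis.

\emph{The finite block.} We have $\dim\cK=|F|$ and $\tr A_\cK=\sum_F\al_i$. So $(A_\cK,\ca_F)$ has a gap function, and its value at $\pm s$ is $\gamma(\pm s)-\min\{\rho_\pm,(s_\pm-s)_+\}$. This is nonnegative by Eq.~\eqref{eq gamma}, because $\rho_\pm<\kappa-\eps$. Hence $\ca_F\in\cD(A_\cK)$.

\emph{The remainder.} Let $\tilde\delta$ be the gap function of $(A_{\cK^\perp},\ca_{I\setminus F})$. The remaining entries lie in $(-\eps,\eps)$, so $\tilde\delta(\pm s)\geq0$ for $s\geq\eps$. Let $0<s<\eps$. We obtain $\tilde\delta(\pm s)$ from $(\delta-\gamma)(\pm s)\geq-2\eps$ in two steps. Removing $\la_{k_+}$ and $\la_{k_-}$ costs at most $2\eps$. Inserting the two new eigenvalues gains at least $\rho-5\eps$. Thus $\tilde\delta(\pm s)\geq\rho-9\eps=\eps$. So $\tilde\delta\geq0$, and (b1) holds.

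Finally, $\delta-\tilde\delta$ involves only finitely many terms. Its limits at $0$ from the right and from the left are finite, and they differ by $\tr A_\cK-\sum_F\al_i=0$. Hence (a) is preserved as well.
\end{proof}

\subsection{Two points in the essential spectrum}\label{sec cut}

\begin{pro}\label{pro cut}
If $(A,\ca)$ is basic of type I and $u<v$, then $\ca\in\cD(A)$.
\end{pro}
\begin{proof}
We reduce the problem to two problems with one essential point each. The spectrum of $A$ is countable, so $A$ is diagonalizable. Fix $t\in(u,v)$ that is neither an eigenvalue nor an entry, and an integer $N$ with $N(v-t)/2>\delta(t)$. We choose $N$ eigenvalues $\la_1,\dots,\la_N>(t+v)/2$, respecting multiplicities, and put $\psi(s)=\sum_{j\leq N}(\la_j-s)_+$. Then $\psi(t)>\delta(t)$. The choice is made as follows.
\begin{enumerate}
\item[(i)] If (b1) holds at $v$, take the $\la_j$ so close to $v$ that $\psi(v)<\min\{\delta(v+),\delta(v-)\}$.
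\item[(ii)] If (b2) holds at $v$ and $\dim\ker(A-v)<\infty$, take all $\la_j<v$.
\item[(iii)] If (b2) holds at $v$ and $\dim\ker(A-v)=\infty$, take all $\la_j=v$.
\end{enumerate}
In every case $\psi\leq\delta$ near $v$. In case (iii) this follows from $(D_\infty)$.

Let $\delta_1=\delta$ on $(-\infty,t]$ and $\delta_1=\min\{\delta,\psi\}$ on $[t,\infty)$. Then $\delta_1=\delta$ near $t$. Also $\delta_1=\psi$ near $v$, and we extend it continuously to $v$. On $(t,\infty)$ it has integer slopes and finitely many breakpoints. So there $\delta_1''=\nu'-\nu_\cb$, where $\nu'$ is a finite counting measure, $\cb$ is a finite family, and the two measures have disjoint supports. At each point, the jump in slope of a minimum of two functions is at most that of a function attaining the minimum. Hence $\nu'\leq\nu_A$.

Write $A=A_1\oplus A_2$, where $A_1$ has the eigenvalues of $A$ below $t$ together with those counted by $\nu'$. Let $\ca_1$ and $\ca_2$ consist of the entries below and above $t$. The pair $(A_1,(\ca_1,\cb))$ has the single essential point $u$ and the gap function $\delta_1\geq0$. It inherits (a) and (b) at $u$. By Sections \ref{sec one} and \ref{sec two}, $(\ca_1,\cb)\in\cD(A_1)$.

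Let $\cX$ be the span of the basis vectors that correspond to $\cb$, and put $Y=A_\cX$. The finite pair $(Y,\cb)$ has a gap function $\zeta\geq0$. The compression of $A$ to the orthogonal complement of the vectors that correspond to $\ca_1$ is $Y\oplus A_2$. So it is enough to show that $\ca_2\in\cD(Y\oplus A_2)$. This pair has the single essential point $v$ and the gap function
$$
\delta_2=\delta-\delta_1+\zeta\geq0\ ,
$$
where $\delta-\delta_1$ is taken to be $0$ at $u$. Near $v$ we have $\delta_2=\delta-\psi+\zeta$. Since $\psi$ and $\zeta$ are continuous, (a) holds for $\delta_2$.

In case (i), condition (b1) holds by the choice of $\psi$. In the other two cases $Y\leq v$ and the entries of $\cb$ are smaller than $v$. Thus $\zeta(v-s)=qs$ for small $s>0$, with $q=\dim\ker(Y-v)$. In case (ii) we get $\delta_2(v-s)=\delta(v-s)+qs$, and the multiplicity of $v$ in $Y\oplus A_2$ is $\dim\ker(A-v)+q$. In case (iii) we still have $\delta_2(v-s)/s\to\infty$. So (b2) holds in both cases, and Sections \ref{sec one} and \ref{sec two} apply again.
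\end{proof}

\subsection{Pairs of type II}\label{sec II}

Let $u<v$ and $\eps>0$. Since $u,v\in\sigma_e(A)$, there is an orthonormal system $\{w_k,w_k'\}_{k\in\N}$ with the following properties. The compression of $A$ to its closed span is diagonal in this system. Each of its vectors is an eigenvector of $A$ or lies in $R(E_A[u,v])$. Finally,
$$
\sum_k\big(\|(A-v)w_k\|+\|(A-u)w_k'\|\big)<\eps\ .
$$
To construct it, use eigenvectors if the endpoint is an eigenvalue of infinite multiplicity or a limit of eigenvalues outside $[u,v]$. Otherwise use vectors from the spectral subspaces of disjoint intervals that approach the endpoint rapidly from inside. We call such a system a \emph{reserve}.

Let $\cE$ consist of the vectors of $R(E_A(v,\infty))$ that are orthogonal to the reserve. This subspace reduces $A$. For $s>v$, replacing $A$ by $A_\cE$ lowers $\tr(A-s)_+$ by at most $\eps$, and only when $s<v+\eps$. So if $\delta\geq0$ on $(v,\infty)$ and $\delta(v+)>0$, then for small $\eps$ this remains true with $A_\cE$ in place of $A$. The same holds at $u$. We always take $\eps$ this small.

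Given a family $\cb=(\beta_l)$ in $(u,v)$ and an infinite set $K\subseteq\N$, we can choose distinct $k(l)\in K$ and unit vectors $z_l\in\gen\{w_{k(l)},w'_{k(l)}\}$ with $\langle Az_l,z_l\rangle=\beta_l$. We denote their closed span by $\cZ(\cb,K)$. The compression of $A$ to this space is diagonal, with eigenvalues $\cb$. Put $\kappa=(v-u)/4$.

\begin{pro}\label{pro II}
If $(A,\ca)$ is basic of type II, then $\ca\in\cD(A)$.
\end{pro}
\begin{proof}
Fix a reserve and split $\N$ into infinite sets $K_1,K_2,K_3$.

\emph{The entries outside $(u,v)$.} Suppose that some entry is $\geq v$. Compress $A$ to $\cE\oplus\cZ\big((v-2\kappa/l)_{l\in\N},K_1\big)$. Consider the family formed by the entries $\geq v$ and the auxiliary numbers $(v-\kappa/l)_{l\in\N}$. This pair has the single essential point $v$. Its gap function is nonnegative, with a positive lower limit on the right of $v$ and an infinite limit on the left. The sum in (a) diverges on the left. So Proposition \ref{pro indefinite} applies. Discarding the auxiliary vectors, we realize the entries $\geq v$ by an orthonormal system in that subspace. In the same way, using $K_2$, we realize the entries $\leq u$ by a system orthogonal to the first one.

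\emph{Case {\rm(d1)}.} The orthogonal complement of the two systems contains $w_k$ and $w_k'$ for $k\in K_3$. So the essential spectrum of the compression of $A$ to it still has endpoints $u$ and $v$. Theorem \ref{teo MT} realizes the remaining entries by an ONB of this complement.

\emph{The remaining case.} By symmetry we may assume that (d1) fails and (d2) holds. Realize the entries $\leq u$ as above, using $K_2$. Realize the entries in $(u,(u+v)/2]$ by vectors $z_l$, using $K_1$. The orthogonal complement of these vectors contains $\cE$ and the reserve vectors indexed by $K_3$. Hence the compression to it, with the remaining entries, belongs to the class $\cA$ of pairs with the following properties:
\begin{itemize}
\item the essential spectrum has endpoints $u$ and $v$;
\item the family is infinite, its entries exceed $u$, and they tend to $v$;
\item $\delta\geq0$ on $(v,\infty)$ and $\delta(v+)=\infty$.
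\end{itemize}

We check the hypothesis of Lemma \ref{lem exhaust} for $\cA$. Let $(A,\ca)\in\cA$ and $x\in\cH$, and choose a reserve for this operator. Let $\cb$ consist of the entries smaller than $v$ together with $(v-\kappa/l)_{l\in\N}$. Put
$$
\cL=\big(\cE\oplus\cZ(\cb,\N)\big)+\C x\ .
$$
Then $A_\cL-v$ is compact. By the min-max principle, the gap function of $(A_\cL,\ca)$ is at least the one obtained without adding $x$. So it is nonnegative and tends to $\infty$ on both sides of $v$. By Proposition \ref{pro indefinite}, $\cL$ has an ONB $\{e_i\}$ with diagonal $\ca$.

Take a finite set $F\ni i_0$ so large that $\cK=\gen\{e_i:i\in F\}$ is within $\eta$ of $x$. The operator $A_{\cK^\perp}$ has the same essential spectrum as $A$. Since $\cK^\perp$ contains $\{e_i\}_{i\notin F}$, Jensen's inequality gives $\sum_{i\notin F}(\al_i-s)_+\leq\tr(A_{\cK^\perp}-s)_+$ for $s>v$. By interlacing, $\tr(A_{\cK^\perp}-s)_+\geq\tr(A-s)_+-|F|\,(M-v)$. Therefore $(A_{\cK^\perp},\ca_{I\setminus F})\in\cA$.
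\end{proof}

Theorem \ref{teo kernel} and Propositions \ref{pro indefinite}, \ref{pro cut} and \ref{pro II} cover all infinite-dimensional basic pairs. Taking direct sums completes the proof of Theorem \ref{teo main}.

\section{Some consequences and an example}\label{sec cons}

Combining Proposition \ref{pro frames} with Theorem \ref{teo main}, we obtain the infinite-dimensional version of the description of completions on which \cite{MRS} is based. The case $\cF_0=\emptyset$ is the frame design problem.

\begin{cor}
Let $\cF_0$ be a Bessel sequence, let $S\geq0$, and put $B=S-S_{\cF_0}$. There is a sequence $\cG$ of excess $p$, with $\|g_i\|^2=\al_i$, such that $(\cF_0,\cG)$ has frame operator $S$, if and only if $B\geq0$ and $(B'\oplus0_p,\ca)$ is a direct sum of at most countably many basic pairs. Here $B'$ is the restriction of $B$ to $\overline{R(B)}$.
\end{cor}

For a compact operator at most one splitting is needed.

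\begin{cor}
Let $A$ be compact, with $\dim\cH=\infty$, and let $\ca$ be an infinite family that tends to $0$. Let $A^\pm$ be the restriction of $\pm A$ to its strictly positive spectral subspace, and let $\ca^\pm$ consist of the strictly positive terms of $\pm\ca$.
\begin{enumerate}
\item If $\delta(0+)>0$ and $\delta(0-)>0$, then $\ca\in\cD(A)$ if and only if $\delta\geq0$ and {\rm(a)} holds at $0$.
\item Otherwise, $\ca\in\cD(A)$ if and only if $\dim\ker A=p_++p_-+\#\{i:\al_i=0\}$ for some $p_\pm$ such that $\ca^\pm\in\cD(A^\pm\oplus0_{p_\pm})$.
\end{enumerate}
The last two conditions are decided by Theorem \ref{teo kernel} or by the finite-dimensional theorem.
\end{cor}
\begin{proof}
Item 1 follows from Lemma \ref{lem deltaB}(2),(3) and Proposition \ref{pro indefinite}. In item 2, any basis with diagonal $\ca$ satisfies $\delta_\cB(0)=0$, so Lemma \ref{lem deltaB}(1) applies. The converse follows by taking direct sums.
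\end{proof}

The next result extends Kadison's theorem on projections. The function $G$ is the one in Eq.~\eqref{eq Green}.

\begin{cor}
Let $0\leq A\leq I$ with $0,1\in\sigma_e(A)$, and let $0<\al_i<1$ for all $i$. Then $\ca\in\cD(A)$ if and only if either $\sum_i\al_i(1-\al_i)=\infty$, or this sum is finite and all of the following hold:
\begin{enumerate}
\item $\tr A(I-A)<\infty$, and $\ca$ accumulates at both $0$ and $1$;
\item $\delta(s)=\sum_iG(s,\al_i)-\tr G(s,A)$ is nonnegative and has integer slopes on $(0,1)$;
\item $\delta(s)$ satisfies $(D_{\dim\ker A})$, and $\delta(1-s)$ satisfies $(D_{\dim\ker(I-A)})$.
\end{enumerate}
\end{cor}
\begin{proof}
Here (d2) and (d3) cannot occur, and $\delta_\cB(0)=\delta_\cB(1)=0$. Necessity follows from Proposition \ref{pro nec basic} and Eq.~\eqref{eq Green}. Conversely, the two alternatives say that the pair is basic of type II or of type I.
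\end{proof}

\begin{exa}
Let $A$ have positive eigenvalues $\la_n=2^{-n}$, $n\geq1$, and a one-dimensional kernel. Take $1/8\geq\eps_1\geq\eps_2\geq\dots\geq0$, and put
$$
\al_1=\al_2=\frac{1+\eps_1}4\ ,\qquad\al_{n+1}=2^{-n}(1+\eps_n-2\eps_{n-1})\quad\text{for }n\geq2\ .
$$
Then $\sum_{i\leq n+1}\al_i=\sum_{j\leq n}\la_j+2^{-n}\eps_n$. So $\ca$ is majorized by $(\la_j)$ and has the same sum. The sufficient condition of \cite{LW} requires that $\eps_n=0$ for large $n$, and the necessary one requires that $\eps_n\to0$.

For $n\geq2$ we have $\la_{n+1}<\al_{n+1}\leq\la_n$. Hence $s-\delta(s)$ is nondecreasing near $0$, and it equals $2^{-n}\eps_n$ at $s=\la_{n+1}$. Theorem \ref{teo kernel} gives
$$
\ca\in\cD(A)\iff\sum_n\eps_n<\infty\ .
$$
In terms of sequences with frame operator $\operatorname{diag}(\la_j)$ and squared norms $\ca$, there is always one with excess $0$, and there is one with excess $1$ exactly when this series converges.
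\end{exa}

\section{Appendix: Finite sections of majorized sequences}

We prove here the approximation lemma used in Proposition \ref{pro indefinite}. Let $(\la_j)$ and $(\al_i)$ be families of strictly positive numbers, each of which is finite (possibly empty) or tends to $0$. For $s>0$ put $\delta(s)=\sum_j(\la_j-s)_+-\sum_i(\al_i-s)_+$.

Fix $0<\kappa<\delta(0+)$, a number $\eps>0$, and finite sets of indices $J_0$ and $F_0$. We call a real number $\tau$ \emph{attainable} if there are finite sets $J\supseteq J_0$ and $F\supseteq F_0$ such that $\gamma(s)=\sum_J(\la_j-s)_+-\sum_F(\al_i-s)_+$ satisfies
$$
\min\{\delta,\kappa\}\leq\gamma\leq\delta+\eps\ \text{ on }(0,\infty)\qquad\text{and}\qquad|\gamma(0)-\tau|<\eps\ .
$$

\begin{lem}\label{lem section}
\begin{enumerate}
\item If $\sum_i\al_i=\infty$, then every finite $\tau$ with $\kappa<\tau\leq\delta(0+)$ is attainable.
\item Let $\sum_i\al_i<\infty$. If $\delta(0+)$ is finite, then it is attainable. If it is infinite, then every sufficiently large $\tau$ is attainable.
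\end{enumerate}
\end{lem}
\begin{proof}
Arrange both families in decreasing order.

1. Both families are infinite, and we may assume that $\eps<\tau-\kappa$. Put $\Delta_k=\sum_{j\leq k}(\la_j-\al_j)$. By Eq.~\eqref{eq partial}, $\liminf_k\Delta_k\geq\delta(0+)\geq\tau$. Fix $k_0$ such that $\Delta_k>\tau-\eps$ for $k\geq k_0$. Since $(\Delta_k)$ is bounded below, there are arbitrarily large $n$ such that $\Delta_k\geq\Delta_n-\eps$ for all $k\geq n$. Choose such an $n$ that exceeds $k_0$ and all indices in $J_0$ and $F_0$, with $\la_n,\al_n<\min\{\eps,\al_{k_0}\}$.

Let $l\geq n$ be the least integer with $\sum_{j\leq n}\la_j-\sum_{i\leq l}\al_i<\tau+\eps$. Take $J=\{1,\dots,n\}$ and $F=\{1,\dots,l\}$. By the minimality of $l$, we have $|\gamma(0)-\tau|<\eps$.

Let $D(s)=\#\{i:\al_i>s\}$. With $k=\max\{D(s),n\}$ we get
$$
\delta(s)-\gamma(s)\geq\sum_{n<j\leq k}(\la_j-s)-\sum_{n<i\leq k}(\al_i-s)=\Delta_k-\Delta_n\geq-\eps\ .
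$$
If $s\geq\al_{k_0}$, then $\gamma(s)=\delta(s)$. If $s<\al_{k_0}$, put $k=\min\{D(s),l\}\geq k_0$. Then
$$
\gamma(s)\geq\sum_{j\leq\min\{k,n\}}\la_j-\sum_{i\leq k}\al_i\ .
$$
The right side equals $\Delta_k$ if $k\leq n$, and it is at least $\gamma(0)$ if $k>n$. In both cases it exceeds $\tau-\eps>\kappa$.

2. Here $\delta(0+)=\sum_j\la_j-\sum_i\al_i$. Choose $F\supseteq F_0$ with $\sum_{i\notin F}\al_i<\eps/2$. Let $J$ index the first $n$ of the $\la_j$, or all of them if there are fewer than $n$. Put
$$
\gamma_n(s)=\sum_{j\in J}(\la_j-s)_+-\sum_i(\al_i-s)_+\ .
$$
Then $\gamma_n\leq\gamma\leq\gamma_n+\eps/2\leq\delta+\eps$. The functions $\gamma_n$ are continuous on $[0,\infty)$ and increase with $n$. The numbers $\gamma_n(0)$ tend to $\delta(0+)$, with increments that tend to $0$.

Choose $n_0$ with $\gamma_{n_0}(0)>\kappa$, and then $r>0$ with $\gamma_{n_0}>\kappa$ on $[0,r]$. For large $n$ we have $\gamma_n=\delta$ on $[r,\infty)$, and therefore $\gamma\geq\min\{\delta,\kappa\}$ everywhere. For each $\tau$ as in the statement, one of these large $n$ satisfies $|\gamma_n(0)-\tau|<\eps/2$.
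\end{proof}

\end{document}
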